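\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\inner}[2]{\langle{#1},{#2}\rangle}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\clconv}{cl\,conv}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{On the cluster value problem for Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  The cluster value problem asks whether the values that a bounded
  holomorphic function on the ball of a Banach space takes on a fiber of
  the spectrum are all limits along weak$^*$ convergent nets.
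  We answer it in the negative, both for $H^\infty$ and for the ball
  algebra. The counterexample is a quadratic polynomial on a Hilbert
  space with a norm arbitrarily close to the Euclidean one, and the
  corona theorem fails on the same ball.
  On every infinite-dimensional superreflexive space, both theorems fail
  for a dense open set of norms.
  For the Euclidean norm itself, we prove the cluster value theorem for
  $H^\infty$.
\end{abstract}

\section{Introduction}

Throughout, $X$ is a complex Banach space, regarded as a subspace of its
bidual $X^{**}$, and $B$ is its open unit ball. We write $H^\infty(B)$ for
the algebra of bounded holomorphic functions on $B$ with the supremum norm,
and $A_u(B)$ for the subalgebra of uniformly continuous ones.

Let $\A$ be one of these two algebras. A \emph{character} of $\A$ is a
nonzero multiplicative linear functional. For $z$ in the closed unit ball
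of $X^{**}$, the \emph{fiber} over $z$ is
\[
 M_z(\A)=\{\phi \mbox{ character of }\A \;|\;
 \phi(x^*)=z(x^*),\ \forall x^*\in X^*\}.
\]
The \emph{cluster set} $\Cl(f,z)$ of $f\in\A$ consists of the limits of
$f$ along nets in $B$ which converge to $z$ in $\sigma(X^{**},X^*)$.
Put $\hat f(\phi)=\phi(f)$. By compactness of the set of characters,
\begin{equation}\label{eq:incl}
 \Cl(f,z)\subset \hat f(M_z(\A)).
\end{equation}
The \emph{cluster value theorem} holds for $\A$ at $z$ if \eqref{eq:incl}
is an equality for every $f\in\A$. The \emph{corona theorem} holds for $\A$
if the evaluations at points of $B$ are weak$^*$ dense in the set of
characters. The second statement clearly implies the first, at every $z$.

For the disc, the cluster value theorem was proved in~\cite{schark}, shortly
before Carleson's corona theorem~\cite{carleson}. Its study in Banach spaces
was begun by Aron, Carando, Gamelin, Lassalle and Maestre~\cite{acglm}, who
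proved it for $A_u$ on a Hilbert space and for $H^\infty$ on $c_0$. The
question of whether it holds in every Banach space is the \emph{cluster
value problem}; see~\cite{acglm,jo14,jo15,cgms}.

The problem has a parallel in monotone operator theory. Marques Alves
and Svaiter~\cite{ms} proved that a class of operators defined by an
inequality in the bidual coincides with Gossez's class (D), which is
defined by bounded nets. They obtain the nets by convex separation in the
product of a weak$^*$ topology and a norm topology, and then move them onto
the graph of the operator. The cluster value problem also compares an
algebraic condition in a bidual with limits of bounded nets. Here the
separation argument gives Theorem~\ref{th:nets}, which describes all
characters of $H^\infty(B)$ by nets of \emph{averages} of evaluations.
What remains is to decide whether averages can be replaced by points.

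We show that they cannot. Our averages are carried by a monotone set, and
monotonicity keeps the convex hull of this set away from the points that
would be needed. This gives Theorem~\ref{th:main}, a negative solution of
the cluster value problem for both algebras, and Corollary~\ref{cr:corona},
a counterexample to the corona theorem on the ball of a Banach space.
Theorem~\ref{th:generic} shows that the failure is generic among the norms
of a superreflexive space. Theorem~\ref{th:hilbert} shows that the Euclidean
norm is an exception, also for $H^\infty$.

For $A_u(B)$, our example contradicts the assertion of~\cite{cgms} that the
cluster value theorem holds whenever $X^*$ has the bounded approximation
property. We return to this in Section~\ref{sec:earlier}.

\section{Basic notions and classical results}

The open unit disc is $\D$ and the unit circle is $\T$. Hilbert space norms
are written $|\cdot|$.

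We use the following facts, for which see~\cite{dineen}. If $P$ is a
continuous $N$-homogeneous polynomial and $\check P$ is its symmetric
$N$-linear form, then
\begin{equation}\label{eq:polar}
 \norm{\check P}\leq e^N\norm{P}.
\end{equation}
If $g$ is holomorphic and $|g|\leq 1$ on a ball with center $z$ and radius
$d$, then the $N$-homogeneous term $g_N$ of its Taylor series at $z$
satisfies Cauchy's inequality $\norm{g_N}\leq d^{-N}$. A bounded function
on an open set is holomorphic as soon as its restrictions to
finite-dimensional sections are.

Let $\delta_x$ be the evaluation at $x\in B$, and let $G$ be the closed
linear span of these evaluations in $H^\infty(B)^*$.

\begin{theorem}[Mujica~\cite{mujica}]\label{th:mujica}
  The natural map of $H^\infty(B)$ into $G^*$ is a surjective isometry.
\end{theorem}

Thus the characters of $H^\infty(B)$ are points of $G^{**}$. Let
$\Delta\subset G$ be the convex hull of the evaluations. We view its
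elements as finitely supported probability measures on $B$. For
$f\in H^\infty(B)$ and $\mu=\sum_j\lambda_j\delta_{x_j}\in\Delta$, put
$f\mu=\sum_j\lambda_jf(x_j)\delta_{x_j}\in G$. Then
\[
 \norm{f\mu}=\sup\Big\{\Big|\int fg\,d\mu\Big|\;\Big|\;
 g\in H^\infty(B),\ \norm{g}\leq1\Big\}.
\]

For $n\geq 1$, let $H_n=\C^n\times\C^n$ with the Euclidean norm. The next
lemma is needed only for Theorem~\ref{th:generic}. It is a routine
consequence of classical theorems, and we derive it in Appendix~\ref{ap:1}.

\begin{lemma}\label{lm:blocks}
  Suppose that $X$ has a complemented infinite-dimensional superreflexive
  subspace. Then there exist an integer $k\geq1$, a constant $c$ and linear
  maps $U_n:H_n\to X$, $V_n:X\to H_n$ such that $V_nU_n=I$, $V_mU_n=0$ for
  $m\neq n$, and
  \[
   \norm{U_n}\leq c,\qquad
   \Big(\sum_n|V_nx|^{2k}\Big)^{1/(2k)}\leq c\norm{x},\quad\forall x\in X.
  \]
\end{lemma}

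\section{Background material}

We take two tools from the convex analysis of monotone operators. The first
is the case of an indicator function in~\cite[Lemma 4.1]{ms}. In that paper
the second factor is the dual of the first, which is not needed for the
argument.

\begin{lemma}\label{lm:mixed}
  Let $Z,W$ be Banach spaces and let $C\subset Z\times W$ be nonempty and
  convex. Suppose that $(\phi,w_0)\in Z^{**}\times W$ satisfies
  \[
   \re\big(\phi(u^*)+w^*(w_0)\big)\leq
   \sup_{(u,w)\in C}\re\big(u^*(u)+w^*(w)\big),
   \qquad\forall (u^*,w^*)\in Z^*\times W^*.
  \]
  Then $(\phi,w_0)$ lies in the closure of $C$ for the product of
  $\sigma(Z^{**},Z^*)$ and the norm topology of $W$.
\end{lemma}
\begin{proof}
  This topology is locally convex and its dual is $Z^*\times W^*$. A point
  outside the closure of $C$ would be strictly separated from $C$ by the
  real part of an element of that dual.
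\end{proof}

The second tool is the fact that convexifying the duality product along a
monotone set produces a majorant of the duality product. This is the basic
property of the $\mathcal S$-function of Burachik and Svaiter~\cite{bs}.
We need it for a general quadratic form, as in Simons~\cite{simons}.
If $q$ is a real quadratic form on a real vector space, call a set $T$
\emph{$q$-monotone} when $q(s-s')\geq0$ for all $s,s'\in T$.

\begin{lemma}\label{lm:mono}
  If $T$ is $q$-monotone and $q\leq c$ on $T$, then $q\leq c$ on $\conv T$.
\end{lemma}
\begin{proof}
  For a convex combination of points $s_i\in T$,
  \[
   \sum_i\lambda_iq(s_i)-q\Big(\sum_i\lambda_is_i\Big)
   =\frac12\sum_{i,j}\lambda_i\lambda_j\,q(s_i-s_j)\geq0. \qedhere
  \]
\end{proof}

\section{Main results}

We begin with the description of characters by bounded nets, which is valid
in every Banach space.

\begin{theorem}\label{th:nets}
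  For $\mathcal F\subset H^\infty(B)$, the following are equivalent:
  \begin{enumerate}
  \item some character of $H^\infty(B)$ vanishes on $\mathcal F$;
  \item there is a net $\{\mu_i\}_{i\in I}$ in $\Delta$ such that
    $\norm{f\mu_i}\to0$ for every $f\in\mathcal F$.
  \end{enumerate}
  Given a character as in item 1, the net can be chosen to converge to it in
  $\sigma(G^{**},G^*)$.
\end{theorem}
\begin{proof}
  Let $\phi$ be a character vanishing on $\mathcal F$. From
  $|\phi(e^g)|\leq\norm{e^g}$ we get $\re\phi(g)\leq\sup_B\re g$ for all
  $g\in H^\infty(B)$. Fix $f_1,\dots,f_m\in\mathcal F$ and consider the
  convex set
  \[
   C=\{(\mu,f_1\mu,\dots,f_m\mu)\;|\;\mu\in\Delta\}\subset G\times G^m.
  \]
  For $g_0,\dots,g_m\in H^\infty(B)=G^*$ we have
  \[
   \re\phi(g_0)=\re\phi\Big(g_0+\sum_{j=1}^mf_jg_j\Big)
   \leq\sup_{\mu\in\Delta}\re\Big(\mu(g_0)+\sum_{j=1}^m(f_j\mu)(g_j)\Big).
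  \]
  So Lemma~\ref{lm:mixed} applies to $(\phi,0)$. Hence, for each
  $\varepsilon>0$, every weak$^*$ neighborhood of $\phi$ contains some
  $\mu\in\Delta$ with $\max_j\norm{f_j\mu}<\varepsilon$. Indexing these
  measures by the finite subset of $\mathcal F$, the neighborhood and
  $\varepsilon$ gives the net.

  Conversely, assume item 2. An identity $\sum_{j=1}^mf_jg_j=1$ with
  $f_j\in\mathcal F$ and $g_j\in H^\infty(B)$ would give
  $1\leq\sum_j\norm{g_j}\,\norm{f_j\mu_i}\to0$. So $\mathcal F$ generates a
  proper ideal, which lies in the kernel of a character.
\end{proof}

Since $\norm{f\delta_x}=|f(x)|$, the corona theorem says that the $\mu_i$
can be taken to be point masses. By the implication $1\Rightarrow2$, any
counterexample must come from measures for which $\norm{f\mu}$ is small
through cancellation. We now construct such measures, and will then apply
the implication $2\Rightarrow1$.

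Let $H$ be the Hilbert sum of the spaces $H_n$. Put $E=\C\oplus_2H$ and
$E_n=\C\oplus_2H_n\subset E$, and write points of $E$ as $s=(\zeta,v)$ with
$v=(v_n)_n$. Define
\[
 p_n(a,b)=2\sum_{j=1}^na_jb_j\quad\mbox{on }H_n,\qquad
 p(\zeta,v)=\sum_np_n(v_n)\quad\mbox{on }E.
\]
Then $|p_n(v_n)|\leq|v_n|^2$, and $p$ is a $2$-homogeneous polynomial with
$|p(\zeta,v)|\leq|v|^2$. Consider the following subsets of $E_n$:
\begin{align*}
 T_n&=\Big\{\Big(\zeta,\frac{(a,b)}{\sqrt{2n}}\Big)\;\Big|\;
   \zeta,a_j,b_j\in\T,\ \ a_j^2=\zeta b_j,\ \ j=1,\dots,n\Big\},\\
 S_n&=\Big\{\Big(\zeta,\frac{(a,\bar a)}{\sqrt{2n}}\Big)\;\Big|\;
   \zeta^n=1,\ \ a_j^3=\zeta,\ \ j=1,\dots,n\Big\}.
\end{align*}
The set $T_n$ is invariant under multiplication by $\T$. The set $S_n$ is a
finite subset of $T_n$, and $p=1$ on $S_n$. Let
\[
 T=\bigcup_nT_n,\qquad K=\conv T,
\]
so that $K$ is bounded, convex and balanced. Let $\nu_n$ be the uniform
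probability on $S_n$. Under $\nu_n$, the number $\zeta$ is a uniform $n$-th
root of unity and, given $\zeta$, the $a_j$ are independent uniform cube
roots of $\zeta$.

The next two lemmas carry the construction. The first rests on the fact
that $\zeta$ is a Lipschitz function of $v$ on $T$. The second says that
polynomials of bounded degree and norm hardly detect this dependence.

\begin{lemma}\label{lm:hull}
  If $(\zeta,v)\in K$, then $|\zeta|\leq1$ and
  \begin{equation}\label{eq:hull}
   |v|\leq1-\frac{1-|\zeta|}{20}.
  \end{equation}
\end{lemma}
\begin{proof}
  Let $q(\zeta,v)=10|v|^2-|\zeta|^2$. On $T$ we have $|\zeta|=|v|=1$, hence
  $q=9$. We claim that $T$ is $q$-monotone.

  Let $(\zeta,v),(\zeta',v')\in T$. If they belong to different sets $T_n$,
  then $|v-v'|^2=2$ while $|\zeta-\zeta'|^2\leq4$. If both belong to $T_n$,
  then $\zeta=a_j^2\bar b_j$ and $\zeta'=(a_j')^2\bar b_j'$ for each $j$, so
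  \[
   |\zeta-\zeta'|^2\leq\big(2|a_j-a_j'|+|b_j-b_j'|\big)^2
   \leq5\big(|a_j-a_j'|^2+|b_j-b_j'|^2\big).
  \]
  Averaging over $j$ gives $|\zeta-\zeta'|^2\leq10|v-v'|^2$, and the claim
  follows.

  By Lemma~\ref{lm:mono}, $q\leq 9$ on $K$, that is,
  $|v|^2\leq1-(1-|\zeta|^2)/10$. Clearly $|\zeta|\leq 1$ on $K$. Now use
  $\sqrt{1-u}\leq1-u/2$ and $|\zeta|^2\leq|\zeta|$.
\end{proof}

\begin{lemma}\label{lm:moments}
  If $P$ is an $N$-homogeneous polynomial on $E_n$, $N\geq0$, and $\ell$ is
  a linear functional on $H_n$, then
  \[
   \Big|\int\zeta\,P(\zeta,v)\,d\nu_n\Big|\leq\frac{2\cdot7^N}{\sqrt n}\norm{P},
   \qquad
   \int|\ell(v)|^2\,d\nu_n=\frac{\norm{\ell}^2}{2n}.
  \]
\end{lemma}
\begin{proof}
  Fix $\zeta\in\T$, let $a_1,\dots,a_n$ be independent uniform cube roots of
  $\zeta$, and denote expectation by $\mathbb E$. Then
  \begin{equation}\label{eq:mom}
   \mathbb Ea_j=\mathbb Ea_j^2=0,\qquad |a_j|=1.
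  \end{equation}
  Hence the $2n$ variables $a_j,\bar a_j$ are orthonormal, which proves the
  second assertion.

  If $n\leq N+1$, the first assertion follows from $|P|\leq2^{N/2}\norm P$ on
  $S_n$ and $\sqrt n\leq2^{N/2}$. For $n>N+1$ we use Lindeberg's replacement
  method~\cite{lindeberg}. Let $a_1',\dots,a_n'$ be uniform cube roots of
  $1$, independent of each other and of the $a_j$. With $e_j$ the unit
  vectors of $\C^n$, define random vectors in $H_n\subset E_n$ by
  \[
   u_j=\frac{(a_je_j,\bar a_je_j)}{\sqrt{2n}},\qquad
   u_j'=\frac{(a_j'e_j,\bar a_j'e_j)}{\sqrt{2n}}.
  \]
  Both have norm $n^{-1/2}$. By \eqref{eq:mom}, both have mean zero, and
  $\mathbb E\beta(u_j,u_j)=\mathbb E\beta(u_j',u_j')$ for every complex
  bilinear form $\beta$. The vector
  \[
   y_j=\Big(\zeta,\ \sum_{i<j}u_i'+\sum_{i>j}u_i\Big)
  \]
  is independent of $(u_j,u_j')$ and has norm at most $\sqrt2$. Expand
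  \[
   P(y_j+u_j)-P(y_j+u_j')=\sum_{m=0}^N\binom Nm
   \Big[\check P\big(y_j^{N-m},u_j^m\big)
        -\check P\big(y_j^{N-m},(u_j')^m\big)\Big],
  \]
  where exponents indicate repeated arguments. The terms with $m\leq2$ have
  mean zero. By \eqref{eq:polar}, the sum of the others has modulus at most
  \[
   2e^N(1+\sqrt2)^Nn^{-3/2}\norm P\leq2\cdot7^Nn^{-3/2}\norm P.
  \]
  Since $y_j+u_j'=y_{j+1}+u_{j+1}$, summation over $j$ yields
  \[
   \Big|\mathbb EP\Big(\zeta,\sum_ju_j\Big)-Q(\zeta)\Big|
   \leq\frac{2\cdot7^N}{\sqrt n}\norm P,
   \qquad Q(\zeta)=\mathbb EP\Big(\zeta,\sum_ju_j'\Big).
  \]
  The law of $\sum_ju_j'$ does not depend on $\zeta$, so $Q$ is a polynomial
  in $\zeta$ of degree at most $N$. As $N+1<n$, the mean of $\zeta Q(\zeta)$
  over the $n$-th roots of unity is zero. Multiplying the last difference by
  $\zeta$ and averaging over these roots ends the proof.
\end{proof}

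We now transport the measures $\nu_n$ to the ball of an arbitrary space.

\begin{lemma}\label{lm:char}
  Let $z\in B$ and $0<r<1$. Let $L_n:E_n\to X$ be uniformly bounded linear
  maps with
  \[
   z+r^{-1}L_n(T_n)\subset\overline B,\qquad\forall n,
  \]
  and let $\mu_n$ be the image of $\nu_n$ under $s\mapsto z+L_ns$. Then
  $\mu_n\in\Delta$, and the following hold.
  \begin{description}
  \item[a)] There are $c,\alpha>0$ such that, for every $n$, every
    $x^*\in X^*$ and every bounded holomorphic function $g$ on the section
    $B\cap(z+L_n(E_n))$,
    \[
     \Big|\int\big(x^*-x^*(z)\big)\,g\,d\mu_n\Big|
     \leq c\,n^{-\alpha}\norm{x^*}\sup|g|.
    \]
  \item[b)] If a continuous polynomial $f$ equals a constant $\lambda$ on
    $\bigcup_n(z+L_n(S_n))$, then $\lambda\in\hat f(M_z(\A))$, both for
    $\A=H^\infty(B)$ and for $\A=A_u(B)$.
  \end{description}
\end{lemma}
\begin{proof}
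  Since $z\in B$ and $T_n$ is invariant under $\T$, we have
  $z+\tau L_ns\in B$ whenever $s\in T_n$ and $|\tau|<1/r$. In particular
  $\mu_n\in\Delta$.

  To prove a), assume $\sup|g|\leq1$ and let $g_N$ be the homogeneous terms
  of the Taylor series of $g$ at $z$. Cauchy's inequality for
  $\tau\mapsto g(z+\tau L_ns)$ gives
  \[
   g(z+L_ns)=\sum_Ng_N(L_ns),\qquad|g_N(L_ns)|\leq r^N,\qquad
   \forall s\in T_n.
  \]
  Take $A>\sup_n\norm{L_n}$ and put $R=7A/(1-\norm z)$. Cauchy's inequality
  on the ball of radius $1-\norm z$ around $z$ gives
  $\norm{g_N\circ L_n}\leq(R/7)^N$. Choose $0<\theta<1$ with
  $\gamma=r^{1-\theta}R^\theta<1$. By Lemma~\ref{lm:moments},
  \[
   \Big|\int\zeta\,g_N(L_ns)\,d\nu_n\Big|
   \leq\min\{r^N,\,2R^Nn^{-1/2}\}\leq2\gamma^Nn^{-\theta/2}.
  \]
  Now write $x^*(L_ns)=\zeta\,x^*(L_n(1,0))+x^*(L_n(0,v))$. For the first
  term, sum the last estimate over $N$. For the second, use the
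  Cauchy--Schwarz inequality and the second assertion of
  Lemma~\ref{lm:moments}. The result is
  \[
   \Big|\int x^*(L_ns)\,g(z+L_ns)\,d\nu_n\Big|
   \leq A\norm{x^*}\Big(\frac{2n^{-\theta/2}}{1-\gamma}+n^{-1/2}\Big),
  \]
  which is a) with $\alpha=\theta/2$.

  For b), note that $(f-\lambda)\mu_n=0$ and that, by a),
  $\norm{(x^*-x^*(z))\mu_n}\to0$ for each $x^*\in X^*$.
  Theorem~\ref{th:nets} provides a character of $H^\infty(B)$ which vanishes
  on $f-\lambda$ and on every $x^*-x^*(z)$. This character and its
  restriction to $A_u(B)$ lie over $z$ and take the value $\lambda$ at $f$.
\end{proof}

\begin{theorem}\label{th:main}
  Let $0<t\leq1/5$. The separable Hilbert space $E$ has a norm $\norm\cdot$
  with
  \[
   (1+t)^{-1}|x|\leq\norm x\leq(1-t)^{-1}|x|,\qquad\forall x\in E,
  \]
  on whose open unit ball $B$ the quadratic polynomial $p$ satisfies
  \begin{enumerate}
  \item $\Cl(p,0)\subset\{\lambda\in\C\;|\;|\lambda|\leq(1-t^2)^2\}$;
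  \item $\hat p(M_0(\A))\supset\D$, for $\A=H^\infty(B)$ and for $\A=A_u(B)$.
  \end{enumerate}
  In particular, the cluster value theorem fails at $0$ for both algebras.
\end{theorem}
\begin{proof}
  Let $D(\zeta,v)=(t\zeta,v)$ and
  \[
   \overline B=\clconv\big(D(K)\cup\{x\in E\;|\;|x|\leq1-t\}\big).
  \]
  This set is closed, convex and balanced, and it lies between the Euclidean
  balls of radii $1-t$ and $\sqrt{1+t^2}$. So it is the closed unit ball of a
  norm with the stated bounds. We claim that
  \begin{equation}\label{eq:waist}
   |v|\leq1-t^2+t|\eta|,\qquad\forall(\eta,v)\in\overline B.
  \end{equation}
  By continuity it is enough to consider
  \[
   (\eta,v)=(1-\kappa)(t\zeta,v')+\kappa(\eta'',v''),
  \]
  with $0\leq\kappa\leq1$, $(\zeta,v')\in K$ and $|\eta''|,|v''|\leq1-t$.
  As $t^2\leq1/20$, Lemma~\ref{lm:hull} gives $|v'|\leq1-t^2+t^2|\zeta|$.
  Moreover $(1-\kappa)t|\zeta|\leq|\eta|+\kappa(1-t)$. Therefore
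  \[
   |v|\leq(1-\kappa)(1-t^2)+t\big(|\eta|+\kappa(1-t)\big)+\kappa(1-t)
   =1-t^2+t|\eta|.
  \]

  If a net $(\eta_i,v_i)$ in $B$ converges weakly to $0$, then $\eta_i\to0$.
  Since $|p(\eta,v)|\leq|v|^2$, item 1 follows from \eqref{eq:waist}.

  For item 2, let $\omega\in\D$. Apply Lemma~\ref{lm:char} with $z=0$,
  $L_n=\omega D|_{E_n}$ and $|\omega|<r<1$. As $p=\omega^2$ on $L_n(S_n)$, we
  get $\omega^2\in\hat p(M_0(\A))$.
\end{proof}

The same ball carries explicit corona data without a solution, and the
obstruction can be measured on finite-dimensional sections.

\begin{corollary}\label{cr:corona}
  Let $B$ be the ball constructed in Theorem~\ref{th:main}, let
  $\omega=1-t^2/4$, and put
  \[
   f_1(\eta,v)=\eta,\qquad f_2=p-\omega^2.
  \]
  Then $|f_1|+|f_2|\geq t^2/4$ on $B$, but the equation $f_1g_1+f_2g_2=1$ has
  no solution in $H^\infty(B)$. More precisely, there are $c',\alpha>0$ such
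  that every holomorphic solution on the $(2n+1)$-dimensional convex domain
  $B\cap E_n$ satisfies
  \[
   \sup|g_1|\geq c'n^\alpha.
  \]
\end{corollary}
\begin{proof}
  If $|\eta|\geq t/2$, then $|f_1|\geq t^2/4$. Otherwise \eqref{eq:waist}
  gives $|v|\leq1-t^2/2$, and so
  $|f_2|\geq\omega^2-(1-t^2/2)^2\geq t^2/4$.

  Let $\mu_n$ be the measures of Lemma~\ref{lm:char} for $z=0$ and
  $L_n=\omega D|_{E_n}$. The function $f_2$ vanishes on their supports.
  Hence, for a solution on $B\cap E_n$ with $g_1$ bounded, part a) of that
  lemma gives
  \[
   1=\int f_1g_1\,d\mu_n\leq c\,n^{-\alpha}\norm{f_1}\sup|g_1|. \qedhere
  \]
\end{proof}

Next we attach a small copy of $K$, as a face, to the ball of a given norm.
The set of equivalent norms on $X$ carries the topology of uniform
convergence on bounded sets.

\begin{theorem}\label{th:generic}
  Suppose that $X$ has a complemented infinite-dimensional superreflexive
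  subspace. Then there is a dense open set of equivalent norms on $X$ for
  which the cluster value theorem fails at some point of the open unit ball,
  both for $H^\infty$ and for $A_u$. For these norms the corona theorem fails
  for both algebras.
\end{theorem}
\begin{proof}
  Fix an equivalent norm $\norm\cdot$, with closed unit ball $\overline B$,
  and $0<\varepsilon<1$. Choose $x_0,x_1\in X$ and $x_0^*,x_1^*\in X^*$ with
  \[
   \norm{x_0}=\norm{x_0^*}=x_0^*(x_0)=x_1^*(x_1)=1,\qquad
   x_0^*(x_1)=x_1^*(x_0)=0.
  \]
  Let $k,U_n,V_n$ be given by Lemma~\ref{lm:blocks}. Since
  $\dim H_{n+2}=\dim H_n+4$, there is a linear isometry $J_n:H_n\to H_{n+2}$
  whose range is orthogonal to $V_{n+2}x_i$ and is annihilated by
  $x_i^*\circ U_{n+2}$, for $i=0,1$. Replacing $U_n$ by $U_{n+2}J_n$ and
  $V_n$ by $J_n^*V_{n+2}$, we may assume that
  \[
   V_nx_i=0,\qquad x_i^*\circ U_n=0,\qquad i=0,1,\quad n\geq1.
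  \]
  Define
  \[
   \rho(x)=\Big(\sum_n|V_nx|^{2k}\Big)^{1/(2k)},\qquad
   F(x)=\sum_np_n(V_nx)^k.
  \]
  Then $\rho$ is a continuous seminorm and $F$ is a continuous
  $2k$-homogeneous polynomial with $|F|\leq\rho^{2k}$.

  On the linear span of the $E_n$ put $L(\zeta,v)=\zeta x_1+\sum_nU_nv_n$.
  The set $L(T)$ is bounded, so $\delta L(K)\subset\varepsilon\overline B$
  for some $\delta>0$. The set
  \[
   \overline B_1=\clconv\Big((1-\varepsilon)\overline B\,\cup\,
   \big(\overline\D x_0+\delta L(K)\big)\Big)
  \]
  lies between $(1-\varepsilon)\overline B$ and $(1+\varepsilon)\overline B$,
  and is the closed unit ball of a norm $\norm\cdot_1$. With
  $A=(\norm{x_1^*}+\sup_{\overline B}\rho)/\varepsilon$, we claim that
  \begin{equation}\label{eq:face}
   \rho(x)\leq\frac{19}{20}\,\delta+|x_1^*(x)|+A\big(1-|x_0^*(x)|\big),
   \qquad\forall x\in\overline B_1.
  \end{equation}
  It is enough to consider
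  $x=(1-\kappa)(\tau x_0+\delta L(\zeta,v))+\kappa y$ with
  $0\leq\kappa\leq1$, $|\tau|\leq1$, $(\zeta,v)\in K$ and
  $\norm y\leq1-\varepsilon$. For such a point,
  \[
   \kappa\varepsilon\leq1-|x_0^*(x)|,\qquad
   (1-\kappa)\delta|\zeta|\leq|x_1^*(x)|+\kappa\norm{x_1^*},
  \]
  and, by \eqref{eq:hull},
  \[
   \rho(x)\leq(1-\kappa)\delta|v|+\kappa\rho(y)
   \leq\frac{19}{20}\,\delta+(1-\kappa)\delta|\zeta|+\kappa\rho(y).
  \]
  These three inequalities give \eqref{eq:face}.

  Choose $\theta\in(1-\varepsilon,1)$ so close to $1$ that
  \[
   b:=\frac{19}{20}\,\delta+A(1-\theta)<\theta^2\delta.
  \]
  Let $\norm\cdot'$ be any norm with
  \begin{equation}\label{eq:between}
   \norm\cdot_1\leq\norm\cdot'\leq\theta^{-1/2}\norm\cdot_1,
  \end{equation}
  and let $B'$ be its open unit ball. Then
  $\theta\overline B_1\subset B'\subset\overline B_1$, and in particular
  $z=\theta x_0\in B'$. By \eqref{eq:face}, the cluster values of $F$ at $z$,
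  relative to $B'$, have modulus at most $b^{2k}$. On the other hand,
  Lemma~\ref{lm:char} applies to $B'$ with $L_n=\theta^2\delta L|_{E_n}$ and
  $r=\theta$, because
  \[
   z+r^{-1}L_n(T_n)=\theta\big(x_0+\delta L(T_n)\big)\subset B'.
  \]
  On $z+L_n(S_n)$ we have $F=(\theta^2\delta)^{2k}>b^{2k}$. So, for both
  algebras, $\hat F$ takes a value on the fiber over $z$ which is not a
  cluster value.

  The norms satisfying \eqref{eq:between} form a neighborhood of
  $\theta^{-1/4}\norm\cdot_1$, and this norm tends to $\norm\cdot$ as
  $\varepsilon\to0$. Hence the set of norms with the stated property has
  dense interior.
\end{proof}

The last result shows that the Euclidean norm cannot be used in
Theorem~\ref{th:main}. For $A_u$ this is proved in~\cite{acglm}.

\begin{theorem}\label{th:hilbert}
  Let $B$ be the Euclidean open unit ball of a complex Hilbert space. Then
  the cluster value theorem holds for $H^\infty(B)$ at every
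  $z\in\overline B$.
\end{theorem}
\begin{proof}
  We first prove a gluing statement. Fix a unit vector $e$ and write
  $x=\xi e+y$, with $\xi=\inner xe$ and $y\perp e$. For $\tau\in\D$ and
  $x\in B$ put
  \[
   \Phi_\tau(x)=\tau e+\frac{1-|\tau|^2}{1-\xi\bar\tau}\,y.
  \]
  From $|y|^2<1-|\xi|^2$ and $(1-|\tau|^2)(1-|\xi|^2)\leq|1-\xi\bar\tau|^2$
  we see that $\Phi_\tau$ is a holomorphic map of $B$ into $B$. Note that
  $\Phi_\tau(x)=x$ when $\tau=\xi$, and that the coefficient of $y$ has
  modulus at most $1+|\tau|<2$.

  \medskip\noindent\emph{Claim. Let $\xi_0\in\overline\D$ and $\delta>0$.
  Let $\Omega,\Omega'\subset B$ be open sets with
  $\Phi_\tau(\Omega)\subset\Omega'$ whenever $\tau\in\D$ and
  $|\tau-\xi_0|<\delta$. If $f_1,\dots,f_m\in H^\infty(B)$ generate the unit
  ideal in $H^\infty(\Omega')$, then $\xi-\xi_0,f_1,\dots,f_m$ generate the
  unit ideal in $H^\infty(\Omega)$.}\medskip

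  Let $\sum_jf_jg_j=1$ with $g_j\in H^\infty(\Omega')$. Take a smooth
  function $\chi$ on $\C$, equal to $1$ near $\xi_0$ and compactly supported
  in $\{|\tau-\xi_0|<\delta\}$, and put
  $\psi(\tau)=(\tau-\xi_0)^{-1}\,\partial\chi/\partial\bar\tau$. Products
  with $\chi$ or $\psi$ are understood to vanish off the support of $\chi$.
  For $(w,x)\in\D\times\Omega$ define
  \[
   I_j(w,x)=\frac1\pi\int_\D\frac{\psi(\tau)\,g_j(\Phi_\tau(x))}{w-\tau}\,
   dA(\tau),\qquad u_j(x)=I_j(\xi,x),
  \]
  where $dA$ is area measure. The numerator is bounded, smooth on
  $\D\times\Omega$ and holomorphic in $x$. Hence $I_j$ is bounded and
  holomorphic in $x$.

  On finite-dimensional sections $I_j$ is also smooth. To see this, split
  the integral with a cutoff in $\tau$, compactly supported in $\D$ and equal
  to $1$ near a given $w_0$. One part is the Cauchy transform of a smooth
  compactly supported function, and the other is holomorphic in $(w,x)$ for
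  $w$ near $w_0$. The Cauchy--Pompeiu formula then gives
  $\partial I_j/\partial\bar w=\psi(w)g_j(\Phi_w(x))$. Therefore
  \[
   \bar\partial u_j=\psi(\xi)\,g_j\,d\bar\xi\qquad\mbox{on }\Omega.
  \]
  The right side makes sense because $x=\Phi_\xi(x)\in\Omega'$ whenever
  $x\in\Omega$ and $|\xi-\xi_0|<\delta$. It follows that the bounded
  functions
  \[
   h_0=\frac{1-\chi(\xi)}{\xi-\xi_0}+\sum_{j=1}^mf_ju_j,\qquad
   h_j=\chi(\xi)g_j-(\xi-\xi_0)u_j\quad(1\leq j\leq m)
  \]
  are holomorphic on $\Omega$. They satisfy
  $(\xi-\xi_0)h_0+\sum_jf_jh_j=1$, which proves the claim.

  Now let $f\in H^\infty(B)$. After subtracting a constant, it suffices to
  show that $0\notin\Cl(f,z)$ implies $\phi(f)\neq0$ for every
  $\phi\in M_z(H^\infty(B))$.

  Suppose first that $|z|=1$, and take $e=z$. Points of $B$ with $\xi\to1$
  converge to $z$ in norm. So, for some $\delta>0$, we have $|f|\geq\delta$
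  on $\Omega'=\{x\in B\,|\,|\xi-1|<\delta\}$. By the claim, with $\Omega=B$
  and $\xi_0=1$, the functions $\xi-1$ and $f$ generate the unit ideal in
  $H^\infty(B)$. As $\phi(\xi-1)=0$, we get $\phi(f)\neq0$.

  Suppose next that $z=0$. Then $|f|$ is bounded away from zero on a
  relative weak neighborhood of $0$ in $B$. So there are $\delta>0$ and
  orthonormal vectors $e_1,\dots,e_m$, with coordinates
  $\xi_i=\inner x{e_i}$, such that $f$ is invertible in $H^\infty(\Omega_m)$,
  where
  \[
   \Omega_j=\{x\in B\;|\;|\xi_i|<2^{j-m}\delta,\ i=1,\dots,j\},\qquad
   \Omega_0=B.
  \]
  For $e=e_j$ and $\tau\in\D$ with $|\tau|<2^{j-m}\delta$, we have
  $\Phi_\tau(\Omega_{j-1})\subset\Omega_j$. Applying the claim with
  $\xi_0=0$ for $j=m,\dots,1$ shows that $\xi_1,\dots,\xi_m,f$ generate the
  unit ideal in $H^\infty(B)$. Again $\phi(f)\neq0$.

  Finally let $0<|z|<1$, and let $\Pi$ be the orthogonal projection onto
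  $\C z$. The M\"obius map
  \[
   \Psi(x)=\frac{z-\Pi x-\sqrt{1-|z|^2}\,(x-\Pi x)}{1-\inner xz}
  \]
  is a weakly continuous holomorphic involution of $B$ which exchanges $0$
  and $z$. Let $\phi$ lie over $z$. Each $x^*\circ\Psi$ is the product of an
  element of $H^\infty(B)$ and an affine function vanishing at $z$, so the
  character $\phi'(g)=\phi(g\circ\Psi)$ lies over $0$. By the previous case,
  \[
   \phi(f)=\phi'(f\circ\Psi)\in\Cl(f\circ\Psi,0)\subset\Cl(f,z). \qedhere
  \]
\end{proof}

\section{Earlier contributions}\label{sec:earlier}

Since the answer turns out to depend on the norm, and not only on the
isomorphism class of the space, we list the closest earlier results.
\begin{enumerate}
\item Aron, Carando, Gamelin, Lassalle and Maestre~\cite{acglm} proved the
  cluster value theorem for $A_u(B)$ at $0$ when $X$ has a shrinking
  $1$-unconditional basis. They also proved it at all points for $A_u$ on a
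  Hilbert space and for $H^\infty$ on $c_0$. The use of M\"obius maps in
  Theorem~\ref{th:hilbert} follows their treatment of $A_u$.
\item Johnson and Ortega Castillo proved it for $H^\infty$ on the ball of
  the continuous functions on a scattered compact space~\cite{jo15}. They
  reduced the problem for separable spaces to $\ell_1$-sums of
  finite-dimensional spaces~\cite{jo14}. A similar reduction for a
  polynomial variant of the problem is given in~\cite{om}.
\item McDonald~\cite{mcdonald} proved it for $H^\infty$ on the Euclidean ball
  of $\C^n$. Sibony~\cite{sibony} found a smoothly bounded pseudoconvex
  domain on which the corona theorem fails.
\item Carando, Galicer, Muro and Sevilla-Peris~\cite{cgms} state cluster
  value theorems for $A_u(B)$ and for algebras of functions of bounded type,
  assuming that $X^*$ has the bounded approximation property.
\end{enumerate}

The space in Theorem~\ref{th:main} is isomorphic to $\ell_2$, so the
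statement on $A_u(B)$ in item 4 cannot hold in that generality. We do not
identify here the step of~\cite{cgms} which is responsible, and we make no
claim about its results on entire functions. The proof of
Theorem~\ref{th:main} is elementary and uses no earlier cluster value
theorem. It shows that a character in the fiber over $0$ need not be
dominated by the supremum over a relative weak neighborhood of $0$ in $B$.

Two further debts should be recorded. The passage from weak to norm
convergence in Theorem~\ref{th:nets} is akin to Day's convexity argument for
invariant means~\cite{day}. The factor $(1-|\tau|^2)/(1-\xi\bar\tau)$ in the
proof of Theorem~\ref{th:hilbert} is the familiar weight in integral formulas
for $\bar\partial$; see~\cite{ba}.

Our results do not decide the cluster value problem for the usual norms of
spaces such as $\ell_1$, nor the corona problem for the Euclidean ball of
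$\ell_2$.

\appendix

\section{Proof of Lemma~\ref{lm:blocks}}\label{ap:1}

We use two classical theorems on real Banach spaces. The first holds, more
generally, in spaces which do not contain the spaces $\ell_1^m$ uniformly.

\begin{theorem}[Figiel and Tomczak-Jaegermann~\cite{ft}, Pisier~\cite{pisier}]
  \label{th:pisier}
  If $Y$ is infinite-dimensional and superreflexive, there is $c_0$ such that
  for every $m$ there are linear maps $U:\R^m\to Y$ and $V:Y\to\R^m$ with
  $VU=I$ and $\norm U,\norm V\leq c_0$, where $\R^m$ is Euclidean.
\end{theorem}

\begin{theorem}[James~\cite{james}]\label{th:james}
  If $Z$ is superreflexive, there are $1<\beta<\infty$ and $c_1$ such that
  every basic sequence $(z_n)$ in $Z$ with basis constant at most $2$
  satisfies
  \[
   \Big\|\sum_n\alpha_nz_n\Big\|
   \leq c_1\Big(\sum_n|\alpha_n|^\beta\norm{z_n}^\beta\Big)^{1/\beta}
  \]
  for all finitely supported real sequences $(\alpha_n)$.
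\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lm:blocks}]
  The maps $V_n$ can be composed with a projection, so we may assume that $X$
  itself is infinite-dimensional and superreflexive.

  We first pass to complex scalars. Apply Theorem~\ref{th:pisier} to the real
  space underlying $X$ and define complex linear maps, of norm at most
  $2c_0$, by
  \[
   U_\C(a+ib)=Ua+iUb,\qquad V_\C x=Vx-iV(ix).
  \]
  The matrix $M=V_\C U_\C$ has real part $I$. Hence
  $2|w|\leq|Mw|+|M\bar w|$ for $w\in\C^m$. Let $W$ be the span of the
  eigenvectors of $M^*M$ with eigenvalue less than $1$. The last inequality
  shows that $W$ meets its complex conjugate only at $0$, so
  $\dim W\leq m/2$. On $W^\perp$ we have $|Mw|\geq|w|$, so $M|_{W^\perp}$ has
  a contractive left inverse defined on $\C^m$. Thus there are complex
  Hilbert spaces $Z$ of arbitrarily large finite dimension, and complex
  linear maps $U:Z\to X$, $V:X\to Z$, with $VU=I$ and
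  $\norm U,\norm V\leq2c_0$.

  We construct by induction the maps $U_n,V_n$ and finite-dimensional
  subspaces $\{0\}=F_0\subset F_1\subset\cdots$ of $X$. At step $n$, take
  $Z,U,V$ as above, with $\dim Z$ so large that there is an isometry
  $J:H_n\to Z$ whose range is orthogonal to $V(F_{n-1})$ and contained in
  $\ker(V_mU)$ for all $m<n$. Put $U_n=UJ$ and $V_n=J^*V$. Then choose
  $F_n\supset F_{n-1}+U_n(H_n)$ such that
  $\norm{x^*}\leq2\norm{x^*|_{F_n}}$ for all $x^*$ in the finite-dimensional
  space $\sum_{m\leq n}V_m^*(H_m^*)$. By construction, $V_nU_n=I$,
  $V_mU_n=0$ for $m\neq n$, $\norm{U_n},\norm{V_n}\leq2c_0$, and $V_m$
  vanishes on $F_n$ for $m>n$.

  Fix $x\in X$. Choose $\ell_n\in H_n^*$ of norm one with
  $\ell_n(V_nx)=|V_nx|$, and put $z_n=\ell_n\circ V_n\in X^*$. Then
  $0<\norm{z_n}\leq2c_0$. For $n\leq n'$, restriction to $F_n$ gives
  \[
   \Big\|\sum_{m\leq n}\alpha_mz_m\Big\|
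   \leq2\,\Big\|\sum_{m\leq n'}\alpha_mz_m\Big\|,
  \]
  so $(z_n)$ is basic with constant at most $2$. Since $X^*$ is
  superreflexive, Theorem~\ref{th:james} yields
  \[
   \sum_n\alpha_n|V_nx|\leq\Big\|\sum_n\alpha_nz_n\Big\|\,\norm x
   \leq2c_0c_1\Big(\sum_n|\alpha_n|^\beta\Big)^{1/\beta}\norm x,
  \]
  with $\beta$ and $c_1$ independent of $x$. Hence the sequence $(|V_nx|)_n$
  has norm at most $2c_0c_1\norm x$ in $\ell_{\beta/(\beta-1)}$. Any integer
  $k$ with $2k\geq\beta/(\beta-1)$ has the required property.
\end{proof}

\end{document}
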